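\documentclass{amsproc}
\usepackage{amssymb}
\def\ZZ{\mathbb Z}\def\PP{\mathbb P}\def\Fb{\overline{\mathbb F}_p}
\def\Oscr{\mathcal O}\def\Ascr{\mathcal A}\def\Bscr{\mathcal B}
\def\Escr{\mathcal E}\def\Fscr{\mathcal F}\def\Pscr{\mathcal P}
\def\oo{\mathfrak o}\def\mm{\mathfrak m}\def\EE{\mathfrak E}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{hypothesis}{Hypothesis (*)}
\theoremstyle{definition}
\newtheorem{step}{Step}\newtheorem{case}{Case}
\numberwithin{equation}{section}

\title[Non-commutative surfaces modulo $p$]{Non-commutative surfaces containing a curve are ruled modulo almost all primes}
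\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study non-commutative projective surfaces which birationally contain a commutative curve. No noetherian or homological conditions are imposed. Assume that the characteristic is zero and that the function skew field is not finite over its center. We show that the surface reduces to a PI domain at almost all places.

Under a mild condition on the Hilbert function we then prove a local form of Artin's conjectural birational classification: almost all reductions are quantum ruled or Sklyanin. Their centers are ruled surfaces on which the ramification is anticanonical. We do not lift this classification back to characteristic zero.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The letter $k$ always denotes an algebraically closed field.

\subsection{Motivation}
Artin and Stafford classified the graded domains of Gelfand-Kirillov dimension two \cite{AS}. In dimension three Artin's conjecture \cite{Ar} predicts that the function skew field is either finite over its center, or of one of the following types.
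\begin{enumerate}
\item[(a)] $K(y;\sigma)$, with $K$ the function field of a curve and $\sigma$ an automorphism.
\item[(b)] $K(y;\delta)$, with $K$ as before and $\delta$ a derivation.
\item[(c)] A Sklyanin skew field. This is the fixed ring of $K(y;\sigma)$ under $P\mapsto -P$, $y\mapsto y^{-1}$, where the curve is elliptic and $\sigma$ is a translation (see \cite{Ar}).
\end{enumerate}
These quantize ruled Poisson surfaces. The Poisson bracket vanishes on an anticanonical curve, and this curve stays commutative after quantization. Van den Bergh's theory of blowing up \cite{VdB} takes the existence of such a curve as its standing hypothesis.

One would like to know whether the presence of a commutative curve already forces a surface onto Artin's list. We will show that it does so modulo almost all primes.

\subsection{Main results}
By a \emph{surface} we mean a connected graded domain $A$ over $k$, generated in degree one, with $\dim A_n=O(n^2)$. Its graded quotient ring is $Q=D[v^{\pm1};\phi]$, where $0\ne v\in A_1$. The division ring $D$ is the \emph{function field} of $A$. A \emph{prime divisor} of $A$ is a surjective $k$-valuation $\nu:D^*\to\ZZ$ with $\nu\phi=\nu$, whose residue ring is the function field of a curve.

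For example, a normal homogeneous element $g$ such that $A/gA$ is a domain of dimension two defines a prime divisor, by \cite{AS}. If $A$ is the Rees ring of a finitely generated domain of quadratic growth, then $\phi$ is inner and the condition $\nu\phi=\nu$ is empty.

Let $k$ have characteristic zero. A \emph{place} is a valuation ring $\oo$ of $k$ with residue field $\Fb$ for some $p$. Every finitely generated subring of $k$ lies in a place. A statement holds for \emph{almost all} places if it holds for all those containing some finitely generated subring. Fix a basis of $A_1$ and let $A_\oo$ be the $\oo$-algebra it generates. A \emph{reduction} of $A$ is a graded quotient of $A_\oo\otimes_\oo\Fb$ which is a domain. It is a surface over $\Fb$.

\begin{theorem}\label{thA}
Let $A$ be a surface with a prime divisor, in characteristic zero. Assume that $D$ is not finite over its center. Then for almost all places $\oo$ there is a reduction $A(\oo)$ which has a prime divisor and satisfies a polynomial identity. For each $n$ we have $\dim A(\oo)_n=\dim A_n$ for almost all $\oo$.
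\end{theorem}

\begin{theorem}\label{thB}
Assume in addition that $\dim A_n=dn^2/2+O(n)$ for some $d$. Then for almost all places the function field of $A(\oo)$ is of type \textup{(a)}, \textup{(b)} or \textup{(c)}. Its center is the function field of a smooth ruled surface on which the ramification curve, counted with its conductors, is numerically anticanonical.
\end{theorem}

The extra hypothesis holds whenever the Hilbert series of $A$ is rational. Note that a general PI surface may have any commutative surface as its center. The theorem says that only those predicted by Artin occur as reductions.

\begin{corollary}\label{corC}
In the situation of Theorem \ref{thB}, $D$ embeds as a $k$-algebra in $K(y;\sigma)$ or $K(y;\delta)$ for some commutative field $K$.
\end{corollary}

These results fall short of Artin's conjecture in two ways. We assume that a prime divisor exists. Furthermore we do not bound, uniformly in $\oo$, the degree in $A(\oo)$ of the generators of $K$ and of $y$. Such a bound is what one needs to return to characteristic zero. Accordingly we do not control the transcendence degree of $K$ in Corollary \ref{corC}.

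\subsection{Construction}
The obstacle to reduction is that a surface is not visibly determined by finitely many numbers. We get around this by studying modules which correspond to generic curves. Such a module can be modified where it meets the prime divisor. If it has as many moduli as possible, then some modification is a Galois conjugate of the original module. This represents $D$ by matrices of difference operators (Section \ref{s3}).

The representation is used twice. Over $\Fb$ it shows that every surface with a prime divisor is PI (Section \ref{s4}). In characteristic zero it yields an Eisenstein theorem for the $\nu$-adic expansions of elements of $D$, and hence the reductions (Section \ref{s5}).

Next we compare the growth of $A(\oo)$ with the linear systems spanned by its reduced norms. This bounds the canonical class of a maximal order (Section \ref{s6}). A minimal model argument then gives the classification (Section \ref{s7}).

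\subsection{Related work}
Much is known inside the birational classes on Artin's list, see \cite{VdB,RSS,Ra}. Chan and Nyman \cite{CN} construct rulings on smooth surfaces under homological hypotheses. For the present status of the conjecture see \cite{CN2,LT}. Bell \cite{Be} proved that filtered deformations of two-dimensional commutative domains are PI in characteristic $p$, see also \cite{BL}.

We borrow several ideas. Modifications along the commutative curve are the source of the Painlev\'e dynamics of Okounkov and Rains \cite{OR}. The ultraproduct of the centers modulo $p$ appears in \cite{BK}. Section \ref{s7} is modeled on the minimal model program of Chan and Ingalls \cite{CI}, although we must allow wild ramification. Its last step is close to \cite{VdB2}.

\section{Preliminaries}
\subsection{Normalizations}
Let $A$ be a surface with a prime divisor $\nu$. Put $a_n=\dim A_n$, so that $a_n\le c_0n^2$ for $n\ge1$. Let $\Oscr$ be the valuation ring and $E$ the residue field. We choose $v$ such that $A_1v^{-1}\subset\Oscr$, and extend $\nu$ to homogeneous elements by $\nu(v)=0$. With $V_j=\phi^j(A_1v^{-1})$ we have
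\[A_nv^{-n}=V_0V_1\cdots V_{n-1}\subset \Oscr.\]
We fix $z\in D$ with $\nu(z)=1$. We also fix $x,y\in\Oscr$ whose residues $\bar x,\bar y$ generate $E$, with $\bar y$ integral over $k[\bar x]$.

\begin{lemma}
For some $n$ the fractions $ab^{-1}$ with $a,b\in A_n$ generate $D$ as a division ring.
\end{lemma}
\begin{proof}
Let $D_j$ be generated by $V_0,\dots,V_{j-1}$. If $V_j\not\subset D_j$ then $a_{j+1}\ge2a_j$. So $V_j\subset D_j$ for some $j$. Then $\phi D_j\subset D_j$, whence $D_j=D$.
\end{proof}
Passing to a Veronese subring does not change $D$. Outside Section \ref{s5} we will therefore assume the following.
\begin{hypothesis}
The fractions of elements of $A_1$ generate $D$. There is $b\ne0$ with $b,xb,yb,zb\in A_1$.
\end{hypothesis}
Non-zero finite dimensional subspaces of $E$ satisfy
\begin{equation}\label{kneser}
\dim UU'\ge\dim U+\dim U'-1.
\end{equation}
Put $P_n=(kb+kxb+kzb)^n\subset A_n$. By \eqref{kneser} its leading terms of value $n\nu(b)+j$ span a space of dimension at least $n-j+1$. Thus $a_n\ge\dim P_n> n^2/2$.

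\section{Curve modules and their symmetries}\label{s3}
In this section the characteristic is arbitrary and \emph{$D$ is not PI}. Let $\Omega\supset k$ be algebraically closed of cardinality $2^{|k|}$. A subscript denotes extension of scalars from $k$. The ring $Q_\Omega$ is a domain, and $x-\lambda$ is not a unit in it for $\lambda\notin k$.

A \emph{curve module} is a graded right $Q_\Omega$-module of finite length. All its homogeneous elements have a non-zero annihilator. Elements are always taken homogeneous, and $sA_n$ stands for $sA_{\Omega,n}$.

\subsection{Growth}
Put $h_s(n)=\dim_\Omega sA_n$.
\begin{lemma}\label{growth}
Let $s\ne0$ be an element of a graded $Q_\Omega$-module.
\begin{enumerate}
\item $h_s(n+1)>h_s(n)$.
\item If $sf=0$ with $0\ne f\in A_{\Omega,e}$, then $h_s(n)\le4c_0en$ for $n\ge1$.
\item Let $S_1,\dots,S_r$ be the non-zero quotients in a filtration of $sQ_\Omega$. Then there are $0\ne s_i\in S_i$ and $c$ such that $\sum_ih_{s_i}(n)\le h_s(n+c)$ for all $n$.
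\end{enumerate}
In particular $Q_\Omega/fQ_\Omega$ has length at most $4c_0e$, and curve modules are finitely presented.
\end{lemma}
\begin{proof}
If equality holds in (1), then $sA_n$ is stable under fractions of elements of $A_1$. So $D$ embeds in a matrix ring over $\Omega$, which is excluded. For (2) note that
\[nh_s(n)\le\sum_{j\le2n}(a_j-a_{j-e})\le ea_{2n}.\]
For (3), clear denominators to lift a non-zero element of each $S_i$ to $sA_c$.
\end{proof}

\begin{lemma}\label{def}
If a curve module is defined over an algebraically closed field $K\subset\Omega$, then so are its composition factors.
\end{lemma}
\begin{proof}
Let $S$ be simple over $Q_K$, with $S_\Omega$ of finite length and $K\neq\Omega$. If $\End S\ne K$ then it contains a field $K(u)$. In that case $S_\Omega$ is free over the non-artinian ring $K(u)\otimes_K\Omega$, which is impossible. So $\End S=K$, and $S_\Omega$ is simple by the density theorem.
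\end{proof}
We let $\delta(S)$ be the least transcendence degree over $k$ of a field of definition of $S$.

\subsection{Lattices}
A \emph{point} is a maximal ideal of the Dedekind domain $E_\Omega$, or equivalently a $k$-embedding $E\to\Omega$. Conjugation by $z$ and $v$ generates a group of automorphisms of $E$. An \emph{orbit} is an orbit of points under this group.

A \emph{lattice} in a curve module $S$ is a finitely generated graded $\Oscr_\Omega[v^{\pm1}]$-submodule $\Lambda$ with $\Lambda Q=S$. Then $(\Lambda/\Lambda z)_0$ is a finitely generated torsion $E_\Omega$-module. Any two lattices satisfy $\Lambda z^c\subset\Lambda'\subset\Lambda z^{-c}$ for some $c$.

For $\Lambda'\subset\Lambda$ and an orbit $\omega$, let $[\Lambda:\Lambda']_\omega$ count the composition factors of $(\Lambda/\Lambda')_0$ which lie in $\omega$. We extend this additively to all pairs, and write $[\Lambda:\Lambda']$ for the sum over $\omega$. We say that $S$ \emph{meets} $\omega$ if $[\Lambda:\Lambda z]_\omega\ne0$. This number does not depend on $\Lambda$. It is additive in $S$, since everything descends to a finitely generated field $K$ and $\Oscr_K$ is noetherian.

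Let $t(S)$ be the transcendence degree over $k$ of the points in the orbits which $S$ meets. If $S$ is simple then each $s\ne0$ generates a lattice $\langle s\rangle$.

\begin{lemma}\label{corner}
Let $S$ be a simple curve module which meets $\omega$, and let $0\ne s\in S$. For every $n$ there is $0\ne s'\in sA_n$ such that $[\langle s\rangle:\langle s'\rangle]_\omega\ge h_s(n)-1$ and
\[h_{s'}(e)\le1+h_s(n+e)-h_s(n)\qquad\text{for all }e.\]
\end{lemma}
\begin{proof}
Choose lattices $\langle s\rangle=\Lambda^0\supset\Lambda^1\supset\cdots$ whose successive quotients are single points of $\omega$. Their intersection contains no lattice, so it is zero. Let $j$ be maximal with $sA_n\cap\Lambda^j\ne0$. This space is spanned by one element $s'$, and $j\ge h_s(n)-1$. Now $s'A_e\subset sA_{n+e}\cap\Lambda^j$, whereas $v^e$ embeds $sA_n/\Omega s'$ in $sA_{n+e}/(sA_{n+e}\cap\Lambda^j)$.
\end{proof}

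For such $S$, let $w(S)$ be the infimum of the numbers $w$ with the following property: for every $r$ there is $s\ne0$ with $h_s(e)\le we+1$ for all $e\le r$.

\begin{lemma}\label{lower}
\begin{enumerate}
\item For each $w<w(S)$ there is $c$ such that $h_s(n)\ge wn-c$ for all $s\ne0$ and all $n$. In particular $1\le w(S)<\infty$.
\item $\delta(S)$ is bounded in terms of an upper bound for $w(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take $r$ for which the property fails. By Lemma \ref{corner}, for every $s$ and $n$ there is $1\le e\le r$ with $h_s(n+e)-h_s(n)>we$. Now iterate.

(2) Let $w>w(S)$ and $e^2/2>we+1$. Some $s\ne0$ is killed by a non-zero element of $A_{\Omega,e}$. So $\delta(S)\le a_e$ by Lemma \ref{def}.
\end{proof}

\subsection{A simple module with two independent points}
\begin{proposition}\label{two}
There is a simple curve module with $t(S)\ge2$.
\end{proposition}
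\begin{proof}
Assume the contrary. Let $f\in P_e\otimes\Omega$ be generic over $k$ and put $M=Q_\Omega/fQ_\Omega$. The residue of $b^{-e}f$ is the generic member of a linear system of dimension at least $e$. The module $M$ meets the orbits of its non-constant zeros, so $t(M)\ge e$. Hence at least $e$ composition factors have $t=1$.

By Lemmas \ref{growth} and \ref{lower} one of them, say $S$, has $w(S)\le4c_0$. It is defined over an algebraically closed field $K$ of transcendence degree at most $\delta_0$, where $\delta_0$ does not depend on $e$. The locus $W\subset\PP(P_e)$ of $f$ over $K$ has codimension at most $\delta_0$.

We claim that $S$ is a composition factor of $Q_\Omega/f'Q_\Omega$ for every $f'\in W(\Omega)$. Join $f'$ to $f$ by an irreducible curve in $W_\Omega$. Its generic point is conjugate to $f$ over $K$. Localizing a finite cover of this curve gives a discrete valuation ring $R$, essentially of finite type over $k$ and containing a field of definition of $S$. It also gives $f_R\in A_{R,e}$ specializing to $f'$, such that $S$ is a subquotient of the generic fiber of $Q_R/f_RQ_R$.

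This module is $R$-flat, and $Q_R$ is noetherian. By the usual Brauer-Nesbitt argument, the composition factors of the special fiber of a finitely generated flat model depend only on the generic fiber, and they do so additively. Since $S$ has a constant model, the claim follows.

Put $r=\lfloor e^2/(2\delta_0)\rfloor-1$. Choose $r$ automorphisms of $\Omega/k$ which make the conjugates of $K$ algebraically independent. The conjugates of $S$ meet different orbits, so they are pairwise non-isomorphic. The conjugates of $W$ have a common point $f'$. Hence $r\le4c_0e$, which is false for large $e$.
\end{proof}

\subsection{Recurrence}
Consider the simple curve modules with $t\ge2$ whose invariant $w$ is at most that of the module in Proposition \ref{two}. By Lemma \ref{lower} we may choose $S$ among them with $\delta(S)$ \emph{maximal}. Put $w=w(S)$. Let $G$ be the group of $Q$-linear homogeneous automorphisms of $S$, of any degree, which are semilinear for some automorphism of $\Omega/k$.

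\begin{proposition}\label{rec}
Let $0\ne s_i\in S$ satisfy $\limsup_ih_{s_i}(e)\le we+1$ for every $e$. After passing to a subsequence there are $T_i\in G$ and a finite dimensional subspace $U$ of some $S_n$ with $s_i\in T_iU$. Furthermore there is $0\ne s\in S$ with
\begin{equation}\label{upper}
h_s(e)\le we+1\qquad\text{for all }e.
\end{equation}
\end{proposition}
\begin{proof}
Fix a non-principal ultrafilter. The ultrapower $\Omega^*$ is isomorphic to $\Omega$ over $k$. Form the graded ultraproduct of the modules $S(\deg s_i)$. Its element $s^*=(s_i)$ satisfies \eqref{upper}, so it generates a curve module $F$ over $\Omega^*$. Let $X\subset F$ be simple.

Choose a finitely generated $k$-algebra $B\subset\Omega^*$ of transcendence degree $\delta(X)$, and a finitely presented model $X_B$ of $X$ with one generator $\xi$ of degree zero. We may include a relation
\begin{equation}\label{rel}
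\xi(\pi(x)+r)=0,\qquad r\in\Oscr z\otimes B,
\end{equation}
where $\pi$ is the characteristic polynomial of $x$ on $(\langle\xi\rangle/\langle\xi\rangle z)_0$ and has coefficients in $B$.

The inclusion $B\subset\Omega^*$ is given by homomorphisms $\theta_i:B\to\Omega$. For most $i$ we obtain a non-zero, hence surjective, map
\begin{equation}\label{spec}
X_B\otimes_{B,\theta_i}\Omega\longrightarrow S(\deg s_i).
\end{equation}
By \eqref{rel} the source has finite length, so Lemma \ref{def} gives
\[\delta(S)\le\trdeg\theta_i(B)\le\delta(X).\]
Each orbit met by $S$ contains a point at which $\bar x$ is a root of $\theta_i(\pi)$. Hence $t(X)\ge t(S)\ge2$. Also $w(X)\le w$, by Lemmas \ref{growth}(3) and \ref{lower}(1).

The maximality of $\delta(S)$ now forces $\theta_i$ to be injective. So the source of \eqref{spec} is conjugate to $X$, and \eqref{spec} is an isomorphism. In particular $w(X)=w$. If $F\ne X$ then Lemma \ref{growth}(1),(3) would give $w(X)\le w-1$. Thus $s^*\in X$, which yields \eqref{upper}.

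Finally $s^*$ lies in the span of finitely many elements of $X_B$. So $s_i$ lies in the span $U_i$ of their images. The $\theta_i$ differ by automorphisms of $\Omega/k$, and therefore the $U_i$ lie in a single $G$-orbit.
\end{proof}

\subsection{Difference operators}
The $z$-adic completion $\hat S_0$ is finite dimensional over $\Omega((z))$. Its lattices, that is the bounded open $\Oscr_\Omega$-submodules, correspond to those of $S$.

\begin{theorem}\label{lax}
There are an automorphism $\gamma$ of $\Omega/k$ and a $\gamma$-semilinear $T\in G$ of degree zero with the following properties.
\begin{enumerate}
\item $\hat S_0$ has a lattice $\Lambda=\bigoplus_j\Lambda_j$ with $T\Lambda_j=\Lambda_jz^{\ell_j}$, where $\Lambda_1\ne0$ and $\ell_1>0$.
\item $S_0$ has finite rank over $\Omega[T;\gamma]$.
\end{enumerate}
\end{theorem}
\begin{proof}
A sequence as in Proposition \ref{rec} exists by the definition of $w$. So we may take $s$ as in \eqref{upper}. In the first two steps $\Lambda$ denotes $\langle s\rangle$. Let $G'\subset G$ be the subgroup of finite index which fixes all orbits met by $S$. Then $\chi_\omega(T)=[\Lambda:T\Lambda]_\omega$ is a homomorphism $G'\to\ZZ$, and it does not depend on the lattice.

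We will show that some $\chi_\omega$ is non-zero on an element of degree zero. Assume not, so that $\chi_\omega=c_\omega\deg$ for constants $c_\omega$.

\begin{step}
\emph{$c_\omega\ge w$ for every $\omega$ met by $S$.} By \eqref{upper} there are $n_i\to\infty$ with $h_s(n_i+e)-h_s(n_i)\le(w+1/i)e$ for $e\le i$. Let $s_i\in sA_{n_i}$ be given by Lemma \ref{corner}. By Proposition \ref{rec} we may assume that $s_i=T_iu_i$ with $T_i\in G'$ and $u_i\in U$.

The numbers $[\Lambda:\langle u_i\rangle]_{\omega'}$ are bounded. Indeed let $\Lambda'\supset U$ be a lattice. The condition $[\Lambda':\langle u\rangle]\ge j$ is equivalent to $[\Lambda':\langle u\rangle+\Lambda'z^j]\ge j$. So it defines a descending chain of closed subsets of $\PP(U)$, whose intersection is empty.

It follows that $[\Lambda:\langle s_i\rangle]_{\omega'}=c_{\omega'}n_i+O(1)$ for every $\omega'$. For $\omega'=\omega$ the left side is at least $h_s(n_i)-1$. Now use Lemma \ref{lower}(1).
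\end{step}

\begin{step}
\emph{$c=\sum_\omega c_\omega$ is at most $w$.} Choose a finite dimensional $U_0\subset\Oscr$ such that $sU_0$ spans $\Lambda/\Lambda z$ in its degree. Choose $0\ne b_0\in A$ with $U_0b_0\subset A$. For $0\ne a\in A$ the set $sU_0b_0a$ spans $\Lambda z^j/\Lambda z^{j+1}$ in its degree, where $j=\nu(b_0a)$. Take for $a$ the monomials in $b$, $zb$ and $v$. We find $j_0$ and an integer $c_1\ge1$ such that $sA_m$ maps onto this layer whenever $j\ge j_0$ and $m\ge c_1j$.

Put $J=[\Lambda:\langle s_i\rangle]=cn_i+O(1)$ and $m=c_1J+n_i$. Since $\Lambda z^J\subset\langle s_i\rangle$, the image of $sA_m$ in $\Lambda/\langle s_i\rangle$ has dimension $J-O(1)$. The kernel contains $s_iA_{m-n_i}$. So for each $\epsilon>0$
\[wm+1\ge J+(w-\epsilon)(m-n_i)-O(1).\]
Divide by $n_i$ and let $i\to\infty$. This gives $c\le w+\epsilon c_1c$.
\end{step}

\begin{step}
Since $t(S)\ge2$, the module $S$ meets at least two orbits, and the two steps contradict each other. So some $T\in G'$ of degree zero has $\chi_\omega(T)\ne0$.

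Decompose $\hat S_0$ according to the slopes of $T$ over $\Omega((z))$ \cite[Ch.~14]{Ke}. The part of slope $\lambda$ consists of the $\xi$ for which $T^n\xi z^{-\lfloor\lambda n\rfloor}$, $n\in\ZZ$, is bounded. It is therefore $D$-stable. Replace $T$ by a power so that the slopes $\ell_j$ are integers. For a lattice $\Lambda'$ in the $j$th part put $\Lambda_j=\sum_nT^n\Lambda'z^{-\ell_jn}$. Some $\ell_j$ is non-zero because $\chi_\omega(T)\ne0$. Inverting $T$ if necessary we obtain (1).
\end{step}

\begin{step}
There is $0\neq s'\in sA\cap(Ts)A$. By \eqref{upper} and Lemma \ref{lower}(1), the codimension $\theta(n)$ of $sA_n$ in $sA_n+TsA_n$ is $o(n)$. The space $\sum_{j\le J}T^jsA_n$ has dimension at most $h_s(n)+J\theta(n)$. So the rank $r(n)$ of $sA_n$ over $\Omega[T;\gamma]$ is $o(n)$, and $r(n)=r(n+1)$ for some $n$. The span of $sA_n$ in $\Omega(T;\gamma)\otimes S$ is then $D$-stable. Since $S$ is simple, (2) follows.\qedhere
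\end{step}
\end{proof}

\section{Surfaces over $\Fb$}\label{s4}
\subsection{Polynomial identities}
\begin{theorem}\label{PI}
Let $A$ be a surface over $k=\Fb$ with a prime divisor. Then $D$ is finite over its center $Z$. The field $Z$ is finitely generated of transcendence degree two, and $\phi$ has finite order on $Z$. In particular $A$ is PI.
\end{theorem}
\begin{proof}
Assume that $D$ is not PI, and use the notation of Theorem \ref{lax}. Conjugation by $z$ has finite order on $E$. So some power of it is unipotent on $\Oscr/\Oscr z^m$, and hence has finite order there. Thus for each $m$ some $z^\mu$, $\mu>0$, is central modulo $z^m$. Put $X=\Lambda/\Lambda z^m$. Its conjugate by $\gamma^i$ is
\[X^{(i)}=\bigoplus_j\Lambda_jz^{i\ell_j}/\Lambda_jz^{i\ell_j+m},\]
and so $X^{(\mu)}\cong X$ as $\Oscr_\Omega$-modules.

The module $S_0$ and its lattice are defined over a finitely generated field $K$. A finite subset of $\Oscr$ acts on $X$ by a tuple of matrices. The closure of the conjugacy class of this tuple has a smallest field of definition, which lies in $K$. An automorphism of $\Omega/k$ preserves the class if and only if it fixes this field. The compositum of all these fields, for all $m$, is finitely generated. Hence a single power $\gamma^\rho$ fixes it. We conclude that $X^{(\rho i)}\cong X$ for all $i$ and $m$.

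Put $n=\dim\Lambda/\Lambda z$. Since $X$ is free of rank $n$ over $\Omega[z]/(z^m)$, it has at most $n$ indecomposable summands. Take an indecomposable summand of $\Lambda_1/\Lambda_1z^m$. Its translates by $z^{\rho\ell_1i}$, $0\le i\le n$, are all isomorphic to summands of $X$. So two of them are isomorphic.

This gives a summand $X'\ne0$ and an endomorphism $u$ with image $X'z^r$, where $0<r\le\rho\ell_1n$. Then $X'$ is generated by $n'=\rho\ell_1n^2$ elements over $\Omega[u]$. Hence its $\Omega[u]$-endomorphisms satisfy the standard identity of degree $2n'$. The ring $\Oscr/\Oscr z^m$ acts faithfully on $X'$, and $n'$ does not depend on $m$. So $\Oscr$ is PI, a contradiction.

Thus $D$ is finite over $Z$, and $Z$ is finitely generated because $D$ is. The valuation $\nu$ shows that $\trdeg Z\ge2$. Let $U\ni1$ be a finite dimensional space generating $Z$. There is $0\ne b'\in A_e$ with $Ub'\subset A_e$, so
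\[\dim U\phi^e(U)\cdots\phi^{e(n-1)}(U)\le a_{en}=O(n^2).\]
Taking initial forms at a general point, the left side is at least $\binom{n+\trdeg Z}{n}$. So $\trdeg Z=2$.

By \cite[Thms.~1.1, 3.2 and \S7]{Ro}, a big subalgebra of $Z[t;\phi^e]$ has dimension three only if a power of $\phi^e$ is a numerically trivial automorphism of a projective model. Such an automorphism lies in an algebraic group over $\Fb$, so it has finite order.
\end{proof}

\section{Reduction modulo $p$}\label{s5}
Now $k$ has characteristic zero and $D$ is not PI. We apply Theorem \ref{lax} to a suitable Veronese subring. The summand $\Lambda_1[z^{-1}]$ of $\hat S_0$ is a left vector space over $\Omega((T;\gamma))$.

\subsection{Series with bounded denominators}
Let $\EE\subset\Omega((T;\gamma))$ consist of the series whose coefficients lie in a ring generated by finitely many $\gamma$-orbits. This is a division ring, with valuation ring $\EE_0=\EE\cap\Omega[[T;\gamma]]$. Let $W$ be the $\EE$-span of the image of $S_0$ in $\Lambda_1[z^{-1}]$. It is non-zero, $D$-stable and finite dimensional.

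\begin{lemma}\label{rho}
For a suitable basis of $W$ the resulting map $\rho:D\to M_r(\EE)$ has the following properties.
\begin{enumerate}
\item If $\nu(a)>0$ then $\rho(a)^n\to0$ in the $T$-adic topology.
\item $\rho(x)\in M_r(\EE_0)$, and its eigenvalues modulo $T$ do not lie in $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let a central variable $X$ act on $W$ by $a$, respectively by $x$. Any $\eta\in W$ is killed by some $\mu\in\EE_0[X]$ which is non-zero modulo $T$. Write $\mu\equiv uq$ with $q$ monic. In the first case we take $q=X^j$ and $u(0)\ne0$. In the second case $u$ collects the roots in $k$, and $q$ the other roots.

Hensel's lemma lifts this to $\mu=\mu_1\mu_2$, with $\mu_2$ monic of the same degree as $q$. At order $n$ one only has to invert the resultant of $u$ and $\gamma^n(q)$. One of $u,q$ is defined over $k$ up to a scalar. So finitely many $\gamma$-orbits of denominators suffice, and $\mu_1,\mu_2\in\EE_0[X]$.

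On each $\Lambda_1z^i/\Lambda_1z^{i+1}$ the operator $\mu_1$ acts as $u$, which is injective. Hence $\mu_2\eta=0$. In the first case this shows that $\eta a^n\to0$. In the second case a basis of $W$ generates an $x$-stable $\EE_0$-lattice with the required eigenvalues.
\end{proof}

\begin{lemma}\label{spread}
Let $c$ be a finite tuple in $\Omega$. For a place $(\oo,\mm)$, let $B\subset\Omega$ be generated over $\oo$ by the $\gamma^ic$, $i\in\ZZ$, and by all $g(\gamma^i\alpha)^{-1}$. Here $\alpha$ runs through the entries of $c$ outside $k$, and $g\in\oo[X]$ is non-zero modulo $\mm$. Then $\mm B\ne B$ for almost all places.
\end{lemma}
\begin{proof}
Put $c_i=\gamma^ic$. For some $j\ge1$ the ideal of $c_j$ over $k(c_i:i<j)$ is generated by polynomials over $k(c_0,\dots,c_{j-1})$. Let $Y$ and $Y'$ be the loci over $k$ of $(c_0,\dots,c_{j-1})$ and $(c_0,\dots,c_j)$. There are two dominant projections $Y'\to Y$. Passing to dense affine open sets, we may assume that these are smooth, as well as the functions $\alpha:Y\to\mathbb A^1$.

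The product $Y_n=Y'\times_Y\cdots\times_YY'$ is smooth over $Y_{n-1}$. Its generic fiber is integral by the choice of $j$. So $Y_n$ is integral, with generic point $(c_0,\dots,c_{n+j-1})$.

For almost all places $Y$, $Y'$ and these finitely many maps have smooth models, whose special fibers are non-empty and irreducible. Then the model of every $Y_n$ is flat over $\oo$, so its coordinate ring embeds in $\Omega$. Its special fiber is non-empty because smooth maps are open. At a generic point of that fiber the $\gamma^i\alpha$, $0\le i\le n$, are transcendental.

A relation $1\in\mm B$ involves finitely many indices $i$. After a shift it would hold in the local ring of such a point, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}
Let $\Sigma\subset D$ consist of $x,y,z^{\pm1}$, their images under $\phi^{\pm1}$, and the given basis of $A_1v^{-1}$. Let $c$ contain the eigenvalues in Lemma \ref{rho}(2), together with generators for the coefficients of $\rho(\Sigma)$. Take $B$ as in Lemma \ref{spread} and put
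\[R=\rho^{-1}M_r\bigl(B((T;\gamma))\bigr).\]
This ring contains $\Sigma$. It also contains the Gauss ring $\oo(x)$, obtained from $\oo[x]$ by inverting the polynomials which are non-zero modulo $\mm$.

For almost all places the minimal polynomial of $\bar y$ over $k(\bar x)$ has irreducible reduction. Then $E_\oo=\oo(\bar x)[\bar y]$ is a valuation ring of $E$, whose residue field $\bar E$ is the function field of a curve over $\Fb$. Every element of $E^*$ is a scalar times a unit of $E_\oo$.

We claim that the image of $R\cap\Oscr$ in $E$ is exactly $E_\oo$. It certainly contains $E_\oo$. If it were larger, it would contain $\lambda^{-1}$ for some $\lambda\in\mm$. Then $\lambda a=1-n$ with $a\in R$ and $\nu(n)>0$. All powers of $\rho(n)$ would be congruent to $1$ modulo $\mm B$. This contradicts Lemma \ref{rho}(1), since $\mm B\neq B$.

Hence the $\nu$-adic closure $\hat R$ of $R$ consists of the Laurent series $\sum g_jz^j$ with
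\[g_j\in\bigoplus_{i<[E:k(\bar x)]}\oo(x)y^i.\]
The quotient $\bar R$ by the closure of $\mm\hat R$ is a complete discretely valued division ring with residue field $\bar E$. For almost all places $\phi^{\pm1}(\bar x)$ has non-constant reduction, and then $\phi$ preserves $\hat R$. We define $A(\oo)$ as the image of $A_\oo$ in the domain $\bar R[v^{\pm1};\phi]$.

For fixed $n$, choose a basis of $A_n$ whose leading terms are independent. They remain independent at almost all places. So for almost all $\oo$
\begin{equation}\label{exact}
\dim\gr_jA(\oo)_n=\dim\gr_jA_n\quad\text{for all }j,\qquad \dim A(\oo)_n=a_n,
\end{equation}
where $\gr$ refers to the valuations. For all $n$ and $\oo$ we have $\dim A(\oo)_n\le a_n$, because $(A_\oo)_n$ is free of rank $a_n$.

Since $x,y,z$ are fractions of elements of $A$, their reductions almost always lie in the function field of $A(\oo)$. So the valuation of $\bar R$ is a prime divisor of $A(\oo)$. Theorem \ref{PI} finishes the proof.\qed

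\section{The center of a reduction}\label{s6}
\subsection{Conventions}\label{conv}
From now on the hypotheses of Theorem \ref{thB} are in force. For each finitely generated subring of $k$ we choose an arbitrary place containing it. We fix an ultrafilter on the set of these subrings which refines the order filter. \emph{Limits and $o(1)$ refer to this ultrafilter, and assertions are made for most indices.} As the places are arbitrary, it suffices to prove Theorem \ref{thB} in this sense.

To simplify the notation, $A,D,Z,E,k,p$ now refer to the varying reduction. The numbers $a_n=dn^2/2+O(n)$ keep their old meaning. Put $N^2=[D:Z]$. The original function field embeds in the ultraproduct of the $D$. So $N\to\infty$, and also $p\to\infty$.

Let $F=\kappa((\pi))$, with $\kappa$ the function field of a curve over $k$. A central division algebra of degree $e$ over $F$ has a commutative residue field, by Tsen's theorem. This field is simple over $\kappa$. Hence the ramification index and the residue degree are at most $e$, and so both equal $e$. The dual of the maximal order under the reduced trace is a power $\operatorname{rad}^{-e\delta}$ of the radical, with $\delta\ge1-1/e$.

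In this way each curve $\Gamma$ on a smooth model $X$ of $Z$ has invariants $e_\Gamma$ and $\delta_\Gamma$. Put $\Delta=\sum\delta_\Gamma\Gamma$. A maximal order $\Ascr$ on $X$ has $c_1(\Ascr)=-N^2\Delta/2$.

\begin{lemma}\label{unif}
\begin{enumerate}
\item If $n$ varies with the index and $n\to\infty$, then $\dim A_n=(d/2-o(1))n^2$.
\item $A_{2N}v^{-2N}$ spans $D$ over $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{kneser} the triples $(n,j,i)$ with $0\le i<\dim\gr_jA_n$ form a semigroup. It generates $\ZZ^3$ by Hypothesis (*). In characteristic zero it has $a_n$ elements of degree $n$. By \cite[\S1]{KK} its growth constant $d/2$ is the area of its convex body. So $d/2$ is the supremum of the growth constants of its finitely generated subsemigroups. Each of these persists in most reductions, by \eqref{exact}.

(2) The completion of $D$ at $\nu$ is a division algebra of degree $N$ \cite{Co}. So $E$ has degree $N$ over the residue field $\kappa$ of $Z$. Multiplication by a conjugate of $k+k\bar x+k\bar y$ strictly enlarges every proper non-zero $\kappa$-subspace of $E$. Hence $A_N$ contains $N$ elements of equal value whose leading terms are independent over $\kappa$. Multiply them by $b^{N-j}(zb)^j$, $0\le j<N$.
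\end{proof}

\subsection{Norms}
We compute intersection numbers on sufficiently high smooth models of $Z$. We write $L\le L'$ if $L'-L$ is numerically effective up to a multiple, that is, equivalent to an effective $\mathbb Q$-divisor. For nef classes the Hodge index theorem gives
\begin{equation}\label{hodge}
(L\cdot L')^2\ge L^2L'^2,\qquad (L\cdot L')\,C^2\le2(L\cdot C)(L'\cdot C).
\end{equation}
Let $U\subset M_r(D)$ be a finite dimensional space containing a unit. We let $L(U)$ be the base point free class of the linear system spanned by $\Nrd(U)$. Put
\[L_{n,r}=\tfrac1rL\bigl(M_r(A_nv^{-n})\bigr),\qquad L_n=L_{n,1}.\]
Then $L_n\le L_{n,r}$ and $L_{m,r}+\phi^mL_{n,r}\le L_{m+n,r}$. In particular $(L_{n,r}^2)^{1/2}$ is superadditive in $n$.

\begin{lemma}\label{vol}
$L_{n,r}^2\le dn^2$ for all $n$ and $r$.
\end{lemma}
\begin{proof}
The index is fixed in this proof. Let $\phi^s$ be trivial on $Z$. Then the $s$th Veronese $A'$ lies in $D[t]$ with $t$ central. Let $\mathsf T$ be generated by the coefficients of the reduced characteristic polynomials of the elements of $A'$. By \cite[\S13.9]{MR}, $\mathsf T$ is affine, $\mathsf TA'$ is finite over $\mathsf T$, and $\mathsf TA'$ shares a non-zero ideal with $A'$.

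The graded quotient ring of $\mathsf T$ is $Z[t^{\pm1}]$. Let $H'$ be the nef $\mathbb Q$-divisor given by $\Oscr(1)$ on $\operatorname{Proj}\mathsf T$. We find $\dim A'_n\sim N^2H'^2n^2/2$, so $N^2H'^2\le ds^2$. On the other hand $A'_nt^{-n}\subset H^0(\Ascr(nH'+\Gamma))$ for a fixed order $\Ascr$ and a fixed divisor $\Gamma$. Hence $L_{sn,r}\le N(nH'+\Gamma)$. Let $n\to\infty$ and use superadditivity.
\end{proof}

\begin{lemma}\label{hopf}
Let $Z'\subset Z$ have index $i$. Let $M$ be the class of a base point free linear system whose ratios generate $Z'$. If $0\ne U\subset D$ and $\Nrd(U)\subset Z'$, then
\[\dim U\le L(U)^2/(2i)+2L(U)\cdot M+1.\]
\end{lemma}
\begin{proof}
The norm is a homogeneous polynomial map without non-trivial zeros on $U$. So $\dim U\le h^0(L)$, where $L=L(U)$ is taken on a model of $Z'$. If $L$ is not big, restrict it to a general member of $M$. Otherwise use a general flag on such a member. Then $h^0(L)$ is at most the number of lattice points in the Okounkov body \cite{LM}. This body has area $L^2/2$ and lies in a square of side $L\cdot M$. Now apply Pick's formula. Passing from $Z'$ to $Z$ multiplies intersection numbers by $i$.
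\end{proof}

The elements $\Nrd(z)$ and $\Nrd(x-\lambda)$ are algebraically independent for general $\lambda\in k$. Indeed the first has non-zero value, and the second has a non-constant residue. Thus $L_1^2\ge1$.

With $s$ as above, choose $n'\equiv1\pmod s$ so large that $L_{n'}^2/n'^2$ is within $1/p$ of $\sup_nL_n^2/n^2$. Let $H$ be the average of $L_{n'}/n'$ under $\phi$. Since $sn'H\le L_{sn'}$ we have $L_{n'}^2/n'^2\le H^2\le d$. Put
\[\|C\|^2=(C\cdot H)^2/H^2-C^2.\]
This defines a seminorm.

\begin{proposition}\label{close}
\begin{enumerate}
\item For some fixed $m_0$ the linear system $L=L_{m_0}$ is birational.
\item $H^2=d-o(1)$, and $L_{n,r}\cdot H\le2dn$ for all $n,r$.
\item $\lim L_m^2=dm^2-O(m)$ and $\lim\|L_m\|^2=O(m)$.
\item If $n\to\infty$ with the index and $r$ is arbitrary, then $L_{n,r}\cdot H/n\to d$ and $\|L_{n,r}\|/n\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
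We have $\sum_{j<sn'}\phi^{jn}L_{n,r}+snn'H\le L_{2snn',r}$. Squaring and using Lemma \ref{vol} gives
\begin{equation}\label{four}
L_{n,r}^2/n^2+2L_{n,r}\cdot H/n+H^2\le4d.
\end{equation}
So $L_{n,r}\cdot H\le2dn$, and $L_m\cdot L_n\le8d^2mn$ by \eqref{hodge}.

Let $Z_m$ be generated by $\Nrd(A_mv^{-m})$. These fields increase, and $[Z:Z_1]\le L_1^2\le d$. So $\lim[Z:Z_m]$ has a constant value $i$ for $m\ge m_0$. Lemma \ref{hopf} gives $a_m\le\lim L_m^2/(2i)+O(m)$. By Lemma \ref{vol} we obtain $i=1$ and the first part of (3).

Superadditivity now shows that $L_n^2/n^2\to d$ whenever $n\to\infty$. The remaining statements follow from \eqref{four} and \eqref{hodge}.
\end{proof}

The images of the systems $L$ are surfaces of bounded degree. Their ultraproduct is a surface over the ultraproduct of the fields $k$, which is algebraically closed of characteristic zero. From now on a \emph{model} $X$ is a smooth projective surface birational to it. For most indices $X$ reduces to a smooth model of $Z$, which we denote by the same letter. Curves and linear systems of bounded degree on these reductions come from $X$. This applies to $L_m$ for fixed $m$.

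\subsection{The canonical class}
The proof of the next lemma follows an idea in \cite{Hi}.
\begin{lemma}\label{sheaf}
Given $X$ and $n$, there are $r$ and a locally free sheaf $\Fscr_n\subset D$ of rank $N^2$ such that $A_nv^{-n}\subset H^0(\Fscr_n)$ and
\[c_1(\Fscr_n)=NM-N^2\Delta/2.\]
Here $M$ is the image of $L_{n,r}$ on $X$. Along each curve $\Fscr_n$ is an ideal of a maximal order, and its norm is $\Oscr_X(M)$.
\end{lemma}
\begin{proof}
Put $U=A_nv^{-n}$. The completion of $D$ along a curve is the endomorphism ring of a vector space over a local division algebra. Choose lattices $\Lambda,\Lambda'$ in this space with $U\Lambda\subset\Lambda'$ and with relative length as small as possible. For all but finitely many curves we take $\Lambda=\Lambda'$, coming from a fixed maximal order. Define $\Fscr_n$ by the local conditions $\Hom(\Lambda,\Lambda')$.

Modulo the radical, $U$ maps no subspace into one of smaller dimension, since otherwise we could lower the relative length. A space of square matrices with this property has an invertible element in $M_r(U)$ for some $r$ (see \cite{IQS}). One $r$ serves for all curves. So the relative lengths are the coefficients of $L_{n,r}$.
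\end{proof}

\begin{proposition}\label{key}
If $C$ is big and base point free on a model $X$, then
\[(K_X+\Delta)\cdot C\le\|C\|^2+o(1).\]
\end{proposition}
\begin{proof}
We work in degrees $n=\theta N$, with $\theta\ge2$ a fixed integer. By Proposition \ref{close}(4) we have $M\cdot C=N(\theta H\cdot C+o(1))$. Let $g$ be the genus of $C$. Fix $l$ with $lC^2>2g-2$, and let $C'\in|lC|$ be general.

By Lemma \ref{unif}(2) the bundle $\Fscr_n|_{C'}$ is generically generated by sections. So it has at most $N^2(\theta H\cdot C'+1+o(1))$ of them. By Lemma \ref{unif}(1) there is therefore a fixed $\theta_1$ for which some $0\ne a\in A_{\theta_1N}$ vanishes along $C'$.

Put $\theta=\theta_1+2$. Along the general curve $C'$ our sheaves are equal to one order, which contains $V_0,\dots,V_{n-1}$. So $aA_{2N}$ gives sections which generically generate $\Fscr_n(-C')$. Hence $H^1(\Fscr_n|_C)=0$ for general $C$, and
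\[h^0(\Fscr_n|_C)=N^2\bigl(\theta H\cdot C-\tfrac12(K_X+\Delta+C)\cdot C+o(1)\bigr).\]

Let $U$ be the kernel of the restriction of $A_nv^{-n}$ to $C$. If $U\ne0$ then $L(U)\le L_n-NC$. So Lemma \ref{hopf} and \eqref{hodge} give
\[\dim U\le N^2\bigl((\theta d-H\cdot C)^2/(2d)+o(1)\bigr).\]
The sum of these two dimensions is at least $\dim A_n=N^2(\theta^2d/2-o(1))$. The terms containing $\theta$ cancel, and the proposition remains.
\end{proof}

Take $C$ very ample. We see that $\Delta$ has bounded degree on each model. Its non-zero coefficients are at least $1/2$. So it is supported on a fixed curve and has a limit $\Delta_\infty$.

\begin{proposition}\label{small}
There is a constant $c$ with the following property. For every $\epsilon>0$ some model carries a big base point free divisor $C$ with
\[(K_X+\Delta_\infty)\cdot C\le\epsilon\sqrt{C^2},\qquad L\cdot C\le c\sqrt{C^2}.\]
\end{proposition}
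\begin{proof}
Fix a model $X_0$ with a very ample divisor $H_0$. All constants below depend only on these. Resolve $L_{m'}$ by point blowups of $X_0$, and write
\[L_{m'}/m'=P_0-\sum\mu_i\Escr_i.\]
Here $P_0$ comes from $X_0$, and the $\Escr_i$ are the total exceptional classes. Propositions \ref{key} and \ref{close}(3) give $K_{X_0}\cdot P_0+\sum\mu_i=O(1)$. So $\sum\mu_i=O(1)$, independently of $m'$.

For $\mu\ge0$, the sum of $\min(1,m\mu)^2/m$ over all powers $m$ of $2$ is at most $4\mu$. Let $J$ be large and $m'=2^{4J}$. Then some $m=2^j$ with $J\le j<2J$ satisfies
\begin{equation}\label{dyadic}
\sum_i\min(1,m\mu_i)^2=O(m/J).
\end{equation}
Put $P=mL_{m'}/m'$, so that $\|P\|=O(1)$. Choose an integral divisor $B_0$ on $X_0$ such that $B_0-mP_0-2H_0$ is nef and bounded. Let $X$ be the blowup of the points with $m\mu_i\ge1$, and put
\[B=B_0-\sum\lfloor m\mu_i\rfloor\Escr_i,\qquad C=K_X+B.\]

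Rounding down preserves the proximity inequalities. Furthermore $B$ has degree at least two on every non-exceptional curve. So $B$ is nef, and $B^2\ge P^2\ge5$. If $C$ had a base point, Reider's theorem \cite{Re} would give an effective $\Gamma$ with $(B\cdot\Gamma,\Gamma^2)$ equal to $(0,-1)$ or $(1,0)$. Such a $\Gamma$ is exceptional, hence equal to some $\Escr_i$. But $B\cdot\Escr_i\ge1$. So $C$ is base point free.

Up to a bounded class, $C-P=\sum e_i\Escr_i$ with $|e_i|\le2\min(1,m\mu_i)$. The sum $\sum(H\cdot\Escr_i)^2$ is bounded by the square of the image of $H$ on $X_0$. So \eqref{dyadic} gives $\|C\|^2=O(m/J)$ and $C\cdot H=dm+O(\sqrt m)$. Thus $C^2\sim dm^2$ and $L\cdot C=O(m)$. Now apply Proposition \ref{key}.
\end{proof}

\section{Ramification and rulings}\label{s7}
\subsection{Three estimates}
The invariants $e$, $\delta$ and $\Delta$ make sense for every Brauer class.
\begin{lemma}\label{local}
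Let $\alpha\in\operatorname{Br}(F)$, with $F$ as in \S\ref{conv}, and assume $p>2\delta$. There is an integer $0\le s<p$ such that
\[\delta=s+1-\frac sp-\frac1e .\]
If $s>0$ then $p\mid e$. If $s=0$ then $e$ is the order of $\alpha$. For $m$ prime to $p$ these statements hold for $m\alpha$ with the same $s$.
\end{lemma}
We call $s+1$ the \emph{conductor} of a non-zero class.
\begin{proof}
Put $c=\lfloor\delta\rfloor$. The maximal order contains an element $u$, generating a separable maximal subfield, for which $\trd u$ has value $c$. Apply Hensel's lemma to $\Nrd(1+\lambda u)$. It shows that $1+\pi^{2c+1}\Oscr_{F'}$ consists of norms from $F'[u]$, for each henselian extension $F'$ with uniformizer $\pi$. By the definition in \cite{Ka}, the Swan conductor of $\alpha$ is at most $2c<p$.

Extend the residue field to its separable closure $\kappa^s$. By \cite[Thm.~3.2]{Ka}, $\alpha$ becomes a sum of Artin-Schreier symbols $[g,f)$ in which $g$ has a pole of order less than $p$. Let $\xi$ be a $p$-basis of $\kappa^s$. Exact forms remove the polar terms in $d\pi/\pi$, and symbols without poles vanish. So $\alpha$ becomes $[g,\xi)$, where $g$ has a pole of order $s<p$.

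If $s=0$ then $\alpha$ is given by an unramified character, of order $e$, and $\delta=1-1/e$. Let $s>0$. The Artin-Schreier extension defined by $g$ is totally ramified, with different exponent $(s+1)(p-1)$. The obvious crossed product order has residue field $\kappa^s(\xi^{1/p})$. So it is the maximal order of a division algebra of degree $p$, and it has the same different exponent.

The original maximal order becomes a hereditary order in $(e/p)\times(e/p)$ matrices over this algebra. Its period is $e/p$, since $\operatorname{rad}^e=(\pi)$. Hence $\delta=(s+1)(1-1/p)+1/p-1/e$. Finally $m\alpha$ becomes $[mg,\xi)$.
\end{proof}

\begin{lemma}\label{adj}
Consider any central division algebra over $Z$, of degree $n$ and with discriminant $\Delta$ on $X$.
\begin{enumerate}
\item Let $\Gamma$ be an irreducible curve, and let $\tilde\Gamma$ be the smooth curve given by the residue field of the local division algebra. Then
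\[(K_X+\Delta)\cdot\Gamma\ge(2g(\tilde\Gamma)-2-\Gamma^2)/e_\Gamma.\]
\item If $F$ is a fiber of a ruling $X\to B$, then $(K_X+\Delta)\cdot F\ge-2/n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $e=e_\Gamma$ and $n=re$. Let $\Ascr$ be a maximal order. Let $\Pscr^j$ be the reflexive powers of its radical along $\Gamma$, and put $\Bscr_j=\Pscr^j/\Pscr^{j+1}$. Then $\Bscr_{j+e}=\Bscr_j(-\Gamma)$, and $\Bscr_0$ is an order in $M_r(k(\tilde\Gamma))$.

The sheaves $\Oscr_{\tilde\Gamma}\Bscr_j$ and $\Bscr_{-j}\Oscr_{\tilde\Gamma}$ are bundles of rank $r^2$ on $\tilde\Gamma$. The matrix trace gives a generically non-degenerate pairing between them, with values in $\Oscr_{\tilde\Gamma}$. So
\[\chi(\Bscr_j)+\chi(\Bscr_{-j})\le2r^2(1-g(\tilde\Gamma)).\]
Sum over $0\le j<e$. The left side becomes $2\chi(\Ascr|_\Gamma)+n^2(1-1/e)\Gamma^2$. Now use $2\chi(\Ascr|_\Gamma)=-n^2(K_X+\Delta+\Gamma)\cdot\Gamma$.

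(2) Let $\Ascr_\eta$ be the restriction to the generic fiber. Over $k(B)$ we have
\begin{equation}\label{chi}
\chi(\Ascr_\eta)=-n^2(K_X+\Delta)\cdot F/2.
\end{equation}
By Tsen's theorem $H^0(\Ascr_\eta)$ is a field. It is linearly disjoint from $Z$ over $k(B)$, so its degree is at most $n$.
\end{proof}

\subsection{An anticanonical model}
Let $\alpha$ be the class of $D$. On each model write $\Delta_\infty=Y+\Xi$, where $Y$ collects the curves with $e\to\infty$. By Lemma \ref{local} the coefficients of $Y$ are the conductors, and those of $\Xi$ have the form $1-1/e$.

Let $m$ be the product of the indices along $\Xi$. The discriminant of $m\alpha$ tends to $Y$. We have $Y\ne0$. Otherwise $m\alpha$ would be unramified on $X$, hence at $\nu$, and this would give $N\le m$. It follows that the index of $m\alpha$ tends to infinity.

\begin{proposition}\label{anti}
On every model $K_X+Y$ is pseudo-effective. There is a model with
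\begin{equation}\label{CY}
K_X+Y\equiv0,\qquad\Xi=0.
\end{equation}
This property is preserved by contracting a $(-1)$-curve and by blowing up a point of $Y$.
\end{proposition}
\begin{proof}
\setcounter{step}{0}
\begin{step}
Apply Lemma \ref{adj} to $m\alpha$. It shows that $K_X+Y$ is non-negative on the components of $Y$ and on the fibers of any ruling. Let $R$ be an extremal ray with $(K_X+Y)\cdot R<0$. It is not spanned by a component of $Y$, so $Y\cdot R\ge0$ and $K_X\cdot R<0$. It is neither a ruling nor the ray of $\PP^2$. So it is spanned by a $(-1)$-curve. Contracting such curves we reach a model on which $K+Y$ is nef. Hence $K_X+Y$ is pseudo-effective.
\end{step}
\begin{step}
Take $X$ and $C$ as in Proposition \ref{small}, with $4c\epsilon<1$. Since $K_X+Y+\Xi$ is pseudo-effective, an extremal ray on which it is negative is spanned by a curve $\Gamma$ with $\Gamma^2<0$. By Lemma \ref{adj}(1) this curve is not in $Y$, and $\Gamma^2=-1$. Its coefficient in $\Xi$ is less than one, so $(K_X+\Gamma)\cdot\Gamma<0$. Thus it is a $(-1)$-curve.

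After contractions we reach a model $X'$ on which $\Theta=K_{X'}+Y+\Xi$ is nef, and $\Theta\cdot C\le\epsilon\sqrt{C^2}$. By \eqref{hodge} we get $\Theta\cdot L\le2c\epsilon<1/2$. But $(K_{X'}+Y)\cdot L$ is a non-negative integer, and $\Xi\cdot L$ is zero or at least $1/2$. So $\Theta\cdot L=0$, whence $\Theta\equiv0$. By Step 1 this forces $\Xi=0$ on $X'$.
\end{step}
\begin{step}
Contractions clearly preserve \eqref{CY}. Blow up a point of $Y$, with exceptional curve $\Gamma$. Then $K+Y\equiv a\Gamma$, and $a\ge0$ by Step 1. If $a>0$ then $\Gamma$ is not in $Y$, so that $a$ is one minus the multiplicity of the point. This is a contradiction, so $a=0$.

If $\Gamma$ is not in $Y$, it meets $Y$ in one point only. The residue of the prime-to-$p$ part of $\alpha$ is then a tame cyclic cover of $\PP^1$ with at most one branch point. It is trivial, so $\Xi$ remains zero.\qedhere
\end{step}
\end{proof}

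\subsection{Proof of Theorem \ref{thB}}
Take $X$ as in \eqref{CY}. Since $Y\ne0$ we may assume, after one blowup, that there is a ruling $X\to B$. Its fiber $F$ has $Y\cdot F=2$. Either $Y$ contains a section, or its horizontal part is an irreducible bisection $\Gamma$. By adjunction $\Gamma$ has arithmetic genus at most one. If it is not rational, then it is smooth elliptic and disjoint from the rest of $Y$.

If $\Gamma$ is rational we change the ruling. Contractions and elementary transformations at general points of $\Gamma$ lead to $\PP^2$, where $Y$ is a singular cubic divisor. Blow up a singular point. The exceptional curve is a section of the new ruling, and it lies in $Y$.

By \eqref{CY} and Lemma \ref{local}
\[(K_X+\Delta)\cdot F=-\sum_{\Gamma\subset Y}\Bigl(\frac{s_\Gamma}p+\frac1{e_\Gamma}\Bigr)\,\Gamma\cdot F\le-\frac{Y\cdot F}N=-\frac2N.\]
Here we use $e_\Gamma\le N$, and $p\le N$ if $s_\Gamma>0$. By Lemma \ref{adj}(2) equality holds. So the horizontal components have $e_\Gamma=N$. By \eqref{chi}, $K=H^0(\Ascr_\eta)$ is a field of degree $N$ over $k(B)$, and $H^1(\Ascr_\eta)=0$. Below $y$ denotes a new element.

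\begin{case}
\emph{$Y$ contains a section.} Let $\Pscr$ be the radical of $\Ascr_\eta$ at this section. Each $\Pscr^{-j-1}/\Pscr^{-j}$ has dimension $N$ over $k(B)$. So $H^0(\Pscr^{-1})=K\oplus Ky=K\oplus yK$, and
\[\bigcup_jH^0(\Pscr^{-j})=\bigoplus_jKy^j=K[y;\sigma,\delta].\]
The quotient ring is $D$. If $\sigma\ne1$, a change of $y$ makes $\delta$ zero. So $D$ has type (a) or (b).
\end{case}

\begin{case}
\emph{The bisection $\Gamma$ is elliptic.} We have $(K_X+\Delta)\cdot\Gamma=-\Gamma^2/N$. By Lemma \ref{adj}(1), $\tilde\Gamma$ is elliptic as well. Extend scalars from $k(B)$ to $k(\Gamma)$, and let $\iota$ be the Galois involution. We obtain a division algebra $D'$, with local index $N$ at two points of the generic fiber. Let $\Pscr_1,\Pscr_2$ be the radicals. The global sections of the extended order form the field $K'=k(\tilde\Gamma)$.

The bimodule $\Pscr_1^{-1}\Pscr_2$ has the same Euler characteristic $N$ as the order. So it has a non-zero section $y$, which generates it on both sides. It follows that $D'=K'(y;\sigma)$, where $\sigma$ generates the Galois group of $\tilde\Gamma\to\Gamma$. This is a translation of order $N$.

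Since $\iota$ exchanges the two points, $\iota(y)=cy^{-1}$ with $c\in K'$. So $\iota\sigma\iota=\sigma^{-1}$, and $\iota$ acts on $\tilde\Gamma$ as $P\mapsto-P$ for a suitable origin. From $\iota^2=1$ we see that $c$ is fixed by the involution $\iota\sigma$. Rescaling $y$ multiplies $c$ by an arbitrary norm for this involution. By Tsen's theorem we may therefore assume $c=1$. Thus $D=D'^{\,\iota}$ has type (c).\qed
\end{case}

\subsection{Proof of Corollary \ref{corC}}
In Case 2 we replace $D$ by $D'$. In both cases the sections of the order on the complement of one point of the generic fiber form a principal ideal domain $R=K[y;\sigma]$ or $K[y;\delta]$. On this affine line $\Fscr_1$ has the form $u^{-1}Ru'^{-1}$ for suitable units $u,u'$.

For $a\in A_1v^{-1}$, the degree in $y$ of $uau'\in R$ is the degree of its reduced norm. This is at most $L_{1,r}\cdot F$, which is bounded by Proposition \ref{close}(2). So after conjugation by $u$, the fractions of elements of $A_1$ have bounded degree in $y$.

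Now pass to the ultraproduct. These fractions generate the original function field, by Hypothesis (*). Hence that field embeds in the skew rational function field over the ultraproduct of the fields $K$.\qed

\appendix
\section{Summary of notations}
\begin{center}
\begin{tabular}{lll}
\bf Symbol&\bf Meaning&\bf Section\\
$Q$, $D$, $\phi$&quotient ring, function field, conjugation by $v$&1.2\\
$\nu$, $\Oscr$, $E$, $z$&prime divisor, its ring, residue field, uniformizer&2.1\\
$h_s$, $\delta(S)$&growth of $sA$, number of moduli of $S$&3.1\\
$t(S)$, $w(S)$&number of independent points, growth rate&3.2\\
$T$, $\gamma$&difference operator and its field automorphism&3.5\\
$Z$, $N$, $\Delta$&center, degree and discriminant of a reduction&6.1\\
$L_{n,r}$, $L$, $H$&classes of reduced norms&6.2\\
$Y$, $\Xi$&ramification of unbounded and of bounded index&7.2
\end{tabular}
\end{center}

\end{document}
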